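# All Density Plateaus Are Open for Bosonic Atoms in a Deep Incommensurate Superlattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ground state of the one-dimensional Bose-Hubbard model with an incommensurate sinusoidal modulation of frequency α is analyzed in the thermodynamic limit, at finite repulsion and with no occupation cutoff. For Diophantine α, weak tunneling and a repulsion exceeding the modulation amplitude, it is proved that every density m+kα below a fixed filling belongs to a gapped plateau. One bound on the tunneling works for all k. There are no other plateaus, and the gapless chemical potentials form a Cantor set of positive measure. For weaker repulsion the same holds at low density.

Bosons in two-color optical lattices are a standard setting for the competition between repulsion and disorder [1,2]. Roth and Burnett [2] diagonalized an eight-site cell of a sinusoidal superlattice and found stable configurations separated by abrupt rearrangements. For incommensurate wavelengths, simulations found incompressible plateaus at some densities m+kα and signs of a fractal structure [3–5]. These are the densities expected of an insulating quasicrystal [6]. For hard-core bosons, which map to free fermions, the question whether all of them occur is the dry ten martini problem. It was solved by Puig for Diophantine α in a strong potential [7], and later much more generally [8]. With interactions, the closest rigorous results are Mastropietro's for weakly interacting fermions [9–11]. There the label k is fixed first, and the couplings are then taken small enough for the leading term of that gap to dominate. We know of no proof that all gaps of an interacting chain are open at one fixed set of couplings.

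This Letter gives such a proof for the Bose-Hubbard chain. The repulsion is fixed, so it exceeds all but finitely many of the gaps.

On a finite interval Λ⊂ℤ with open ends, the Hamiltonian is

$$H_\Lambda=-J\sum_x\big(a_x^\dagger a_{x+1}+a_{x+1}^\dagger a_x\big)+\sum_x\Big[\tfrac V2 n_x(n_x-1)+\big(\epsilon(\theta+x\alpha)-\mu\big)n_x\Big],\tag{1}$$

with $\epsilon(\varphi)=-\Delta\cos^2\pi\varphi$ and $J,V>0$. We set $\Delta=1$. We assume $\|k\alpha\|\ge\gamma|k|^{-\tau}$ for $k\ne0$, where $\gamma>0$, $\tau\ge1$, and $\|\cdot\|$ is the distance to ℤ. Almost every α satisfies such a condition. At $J=0$ a site passes from $\bar n$ to $\bar n+1$ atoms at a chemical potential in the *band* $[\bar nV-\Delta,\bar nV]$.

**Theorem.** *Let $\mathcal I$ be a compact interval that meets exactly one band $\mathcal A$. There are $J_0,c,C>0$, depending only on $V,\gamma,\tau,\mathcal I$, such that the following holds for $0<J<J_0$, all θ, and $\mu\in\mathcal I$.*

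*(a) The ground-state density $\rho(\mu)=\lim\langle N\rangle/|\Lambda|$ exists. It is continuous, nondecreasing and independent of θ.*

*(b) Every number $m+k\alpha$ in $\rho(\mathcal I)$, with integers $m$ and $k\neq0$, is the density of a plateau, and*

$$J^{C|k|^3}\le\text{width of the plateau}\le J^{c}\,e^{-c\log^2|k|}.$$

*(c) If ρ is constant near μ, then $\rho(\mu)\in\mathbb Z+\alpha\mathbb Z$, and $H_\Lambda$ has a unique ground state with a uniform gap along some sequence $\Lambda\uparrow\mathbb Z$. At every other μ the gap tends to zero along all such sequences.*

*(d) The set Σ of these gapless μ is closed and nowhere dense, with no isolated point in the interior of $\mathcal I$. Its measure tends to that of $\mathcal A\cap\mathcal I$ as $J\to0$.*

For $V>\Delta$ the bands are disjoint, so the theorem covers all densities below any fixed filling. For $V\le\Delta$ it covers all densities up to any value below $\frac2\pi\arcsin\sqrt{V/\Delta}$.

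A plateau with large label comes from tunneling between two distant resonant regions. We locate these regions by an induction over length scales, modeled on the single-particle analysis of Sinai and of Fröhlich, Spencer and Wittwer [12]. Two many-body problems arise. Each region must be decoupled from an arbitrarily large, possibly gapless environment. Also, the effective interaction between the two regions must not cancel their tunnel splitting. Lemmas 1–4 solve the first problem and Lemmas 5 and 6 the second.

We enlarge $\mathcal I$ slightly and let $c,C$ denote constants with the dependence stated above. We repeatedly use the Davis–Kahan bound [13]. If $A\ge\lambda+d$ on a spectral subspace with projection Π, and $h\le\lambda$ is a Hermitian matrix, then

$$\|\Pi X\|\le\|AX-Xh\|/d .\tag{2}$$

For $H'=H_\Lambda+W$ with $W$ self-adjoint and $\|W\|\le1$, let $\tilde H$ be $H'$ minus its ground-state energy. The letter $T$ denotes an isometry onto a span of eigenvectors, with $\tilde HT=Th$ and $0\le h\le1$. The number of atoms in $Y$ is $N_Y$.

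**Lemma 1.** *For every interval $Y\subset\Lambda$,*

$$\tfrac V4\sum_{x\in Y}n_x^2\le\tilde H+C|Y|.\tag{3}$$

*If $W$ acts outside $Y$, then $\|\mathbf 1(N_Y\ge m)T\|\le2^{C|Y|-m}$.*

*Proof.* In a ground state of $H_1=H_\Lambda-\frac V4\sum_Yn_x^2$, the inequality $\langle a_x^\dagger[H_1,a_x]\rangle\ge0$ gives $\frac V2\langle n_x^2\rangle\le C\max_y\langle n_y\rangle$. Hence $\langle n_x^2\rangle\le C$ for all $x$. Using this state as a trial state for $H_\Lambda$ proves (3).

Let $\Pi=\mathbf 1(N_Y\ge m)$ and $A=\Pi\tilde H\Pi$. Let $y$ run over the outer neighbors of $Y$, with $y'\in Y$ adjacent to $y$. For $m\ge C|Y|$, (3) gives $A\ge C_1m+\frac V4\sum_yn_y$ on the range of Π, with $C_1$ as large as we wish. Moreover

$$A\Pi T=\Pi Th+J\sum_ya_ya_{y'}^\dagger\mathbf 1(N_Y=m-1)T .$$

Since $\|A^{-1/2}a_y\|\le C$, applying $A^{-1}$ gives $\|\Pi T\|\le\frac12\|\mathbf 1(N_Y\ge m-1)T\|$. ∎

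How can a piece of the chain be insulating whatever happens outside it? We combine the principle that local perturbations perturb locally [14] with local unitary dressing, familiar from gap-stability proofs [15].

A *frame* consists of occupations $\nu_x$ and a unitary $U$ made of layers of number-conserving gates on disjoint intervals. Its range is the sum, over layers, of the largest gate length. An operator $UAU^\dagger$ with $A$ supported on $Y$ is said to act on the *dressed* sites $Y$. Dressed and ordinary supports differ by at most the range. The vacuum is $\Omega=U\bigotimes|\nu_x\rangle$. Let $P_Y$ project onto the vacuum $\Omega_Y$ of the dressed sites $Y$, and put $Q_Y=1-P_Y$.

An $(r,\delta)$-*environment* of $x\in\Lambda$ is a Hamiltonian $H'=H_{\Lambda'}+W$ such that Λ′ and Λ agree within distance $r$ of $x$, $W$ acts beyond that distance, and $\|W\|\le\delta\le1$. In an environment only the gates near $x$ are used. The site $x$ is $(r,\delta,\eta)$-*rigid* if the frame has range at most $r$ and

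$$\|Q_x\,\mathbf 1(\tilde H\le\delta)\|\le\eta\quad\text{in every }(r,\delta)\text{-environment of }x.$$

Fix a small absolute constant $\zeta>0$. We write $\mathcal O(\eta^s)$ for anything of norm at most $\eta^{s-A\zeta}$, with $A$ an absolute constant. The parameter η is taken small enough to absorb all other constants. In Lemmas 2–4, $r$ and the lengths of all local regions are $\mathcal O(1)$ in this sense.

Call an operator $A$ *tame* if it conserves particle number, acts on such a region $Y$ away from $W$, and has norm $\mathcal O(1)(1+m)^2$ when $N_Y=m$. Local parts of $H$ are tame. So are their commutators with local number-conserving operators of norm $\mathcal O(1)$. Let $D$ be a set of nearby rigid sites and let $h\le\delta$. Cutting at $N_Y=C|Y|+C\log(1/\eta)$ with Lemma 1 gives

$$AT=\mathcal O(1),\qquad AQ_DT=\mathcal O(\eta).\tag{4}$$

If $A$ acts on the dressed sites $D$, it follows that $AT=A\Omega_D\otimes\langle\Omega_D|T+\mathcal O(\eta)$ and $A\Omega=\mathcal O(1)$.

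**Lemma 2.** *Let all sites within $2r$ of $x$ be $(r,\delta,\mathcal O(\eta))$-rigid, and let $P$ be their vacuum projection. Take a $(3r,\delta-\eta^\zeta)$-environment, with $h\le\delta-2\eta^\zeta$. If*

$$\tilde HX-Xh=F+G,\qquad PF=F,\qquad\|X\|,\|F\|\le1,$$

*then $Q_xX=\mathcal O(\eta^{1/2})+\mathcal O(1)\|G\|$.*

*Proof.* Put $T_0=PT=T+\mathcal O(\eta)$, $X'=(1-TT^\dagger)X$ and $F'=(1-T_0T_0^\dagger)F$. Then $PF'=F'$ and $T_0^\dagger F'=\mathcal O(\eta)$. Also $\tilde HX'-X'h$ differs from $F'$ by at most $\|G\|+\mathcal O(\eta)$.

Let $\lambda=\eta^{1/2}$. The operator $-\lambda(F'T_0^\dagger+T_0F'^\dagger)$ has the form $P\otimes W_1$, with $\|W_1\|\le2\lambda$. Extended by the identity, $W_1$ acts farther than $r$ from $x$. Thus $H'+W_1$ is an $(r,\delta)$-environment.

We have $W_1T=-\lambda F'+\mathcal O(\lambda\eta)$. Therefore $T_1=T+\lambda X'$ satisfies

$$\|(\tilde H+W_1)T_1-T_1h\|\le\lambda\|G\|+\mathcal O(\eta).$$

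The ground-state energy has moved by at most $2\lambda$. So (2) and rigidity give $Q_xT_1=\mathcal O(\eta)+\mathcal O(1)\lambda\|G\|$. Subtract $Q_xT=\mathcal O(\eta)$, divide by λ, and use $Q_x(X-X')=\mathcal O(\eta)$. ∎

**Lemma 3.** *Let $2\le r\le\eta^{-\zeta}$ and $\delta\ge\eta^{\zeta/2}$. Gates can be added so that $x$ becomes $(C_0r,\delta-2\eta^\zeta,\eta^{5/4})$-rigid whenever all sites within $C_0r$ of $x$ were $(r,\delta,\eta)$-rigid. Here $C_0$ is absolute and the $\nu_x$ are unchanged. Each new gate depends only on the data within distance $C_0r$.*

*Proof.* Divide ℤ into blocks of length $3r$. Each term of $H=H_\Lambda$ acts on at most two adjacent dressed blocks. Sorting by the leftmost excited block gives

$$(H-\langle\Omega,H\Omega\rangle)\Omega=\sum_jv_j\Omega .$$

Here $v_j$ is a *creation operator* on blocks $j,j+1$. By this we mean an operator $|\xi\rangle\langle\Omega_Y|$, with ξ orthogonal to $\Omega_Y$ and of the same particle number.

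Consider $j$ well inside the rigid region, and let ψ be a ground state of $H$ with definite particle number. From $\langle\psi,[v_j^\dagger,H]\psi\rangle=0$ and (4) we get $\|v_j\|^2=\mathcal O(\eta)\|v_j\|$. Hence $v_j=\mathcal O(\eta)$.

We first construct a creation operator $u_j$ on the blocks $|i-j|\le2$ with

$$u_j=\mathcal O(\eta),\qquad([H,u_j]+v_j)\Omega=\mathcal O(\eta^{3/2}).\tag{5}$$

Since $v_j$ excites block $j$, rigidity gives $\mathbf 1(\tilde H\le\delta)v_j\psi=\mathcal O(\eta^2)$. So $X=-\tilde H^{-1}\mathbf 1(\tilde H>\delta)v_j\psi$ obeys $X=\mathcal O(\eta)$ and $\tilde HX=-v_j\psi+\mathcal O(\eta^2)$. On nearby blocks other than $j,j+1$, the source $v_j\psi$ is in the vacuum up to $\mathcal O(\eta^2)$. Lemma 2, after rescaling, gives $Q_yX=\mathcal O(\eta^{3/2})$ on the blocks $|i-j|=3,4$.

Let $D$ be the union of the blocks $|i-j|\le4$. Contract $X$ outside $D$ with the vector $\langle\Omega_D|\psi\rangle$. The result is $u_j\Omega_D+\mathcal O(\eta)\Omega_D+\mathcal O(\eta^{3/2})$ for a creation operator $u_j=\mathcal O(\eta)$ on $|i-j|\le2$. For any creation operator $u$ of norm one on $|i-j|\le3$,

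$$\mathcal O(\eta^2)=\langle u\psi,\tilde HX+v_j\psi\rangle=\langle[H,u]\Omega,u_j\Omega\rangle+\langle u\Omega,v_j\Omega\rangle+\mathcal O(\eta^{3/2}).$$

Here we used $\tilde Hu\psi=[H,u]\psi$ and (4). Because the nearby $v_i$ are $\mathcal O(\eta)$, the first term on the right equals $\langle u\Omega,[H,u_j]\Omega\rangle+\mathcal O(\eta^2)$. For the same reason $\langle\Omega,[H,u_j]\Omega\rangle=\mathcal O(\eta^2)$. This proves (5). Condition (5) is local, so we may select $u_j$ by a fixed rule from the local data.

Now apply the dressed gates $\exp(u_j-u_j^\dagger)$ in five layers, and expand the conjugated Hamiltonian. To first order, $v_j\Omega$ is replaced by $(v_j+[H,u_j]+u_j^\dagger H)\Omega$. The last term is $\mathcal O(\eta^2)$, as are the local remainders of the expansion. In the new frame, therefore,

$$Q_YH\Omega=\mathcal O(\eta^{3/2})\tag{6}$$

for intervals $Y$ well inside the rigid region. The new range $r'$ is an absolute multiple of $r$. Each $Q_y$ has changed by $\mathcal O(\eta)$, so the sites are still rigid with accuracy $\mathcal O(\eta)$.

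Finally take a $(C_0r,\delta-2\eta^\zeta)$-environment of $x$, and let $T$ span its levels up to $\delta-2\eta^\zeta$. Let $Y$ and $D$ be the new dressed sites within $2r'$ and $6r'$ of $x$. Then $X=Q_DT$ is $\mathcal O(\eta)$ and

$$\tilde HX-Xh=-[H,P_D]T .$$

The right side is $\mathcal O(\eta)$ by (4) and (6). Its part in the range of $Q_Y$ is $-Q_YHP_DT$, which is $\mathcal O(\eta^{3/2})$ by (6). Lemma 2, after rescaling, gives $Q_xT=Q_xX=\mathcal O(\eta^{3/2})$. This is at most $\eta^{5/4}$ if ζ is small. ∎

For a dressed interval $Y$, let $H_Y$ be the compression of $H$ to the vacuum outside $Y$, up to an additive constant.

**Lemma 4.** *(i) Let the $3r$ sites on each side of $Y$ be $(r,\delta,\eta)$-rigid. Let $H_Y$ have a simple ground state with gap at least $2\delta'$, where $\eta^\zeta\le\delta'\le\delta$. Then one gate on $Y$ and new occupations on $Y$ make its sites $(|Y|+10r,\delta',\mathcal O(\eta))$-rigid.*

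*(ii) Let $|\Lambda|=\mathcal O(1)$. Let all sites be $(r,\delta,\mathcal O(\eta))$-rigid outside intervals $Y_i$ that are at least $3r$ apart. In each particle-number sector, the levels of $H_\Lambda$ within δ of its ground state agree up to $\mathcal O(\eta)$ with those of $\sum_iH_{Y_i}+\mathrm{const}$. So do the spectral subspaces of groups of such levels isolated by $\eta^\zeta$.*

*Proof.* (i) Let $P$ be the vacuum projection of the two rigid margins. Then $PH'P=H_Y+H_{\rm out}$, and its minimum is at least the ground-state energy of $H'$. By (4), $P\tilde HP\,PT-PTh=\mathcal O(\eta)$. For $h\le\delta'$, (2) shows that $PT$ is in the ground state of $H_Y$ up to $\mathcal O(\eta)$. Choose a number state with the same particle number, and a gate taking it to this ground state.

(ii) Let $P$ be the vacuum projection of all rigid sites. The same identity holds, and $T^\dagger PT=1+\mathcal O(\eta^2)$. Apply the min–max principle in each sector, and then (2). ∎

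Why can the interaction not close a tunneling gap? The next statement is an ordering of levels in the spirit of Lieb and Mattis [16].

**Lemma 5.** *Give two copies of the chain the Hamiltonian $H_\Lambda\otimes1+1\otimes H_\Lambda+W$, where $W$ is any real function of the total occupations $m_x$ of both copies. The lowest energy with $(N,N)$ atoms is at most the lowest energy with $(N+1,N-1)$ atoms.*

*Proof.* We use three facts about the Lorentzian polynomials of Brändén and Huh [17].

- Linear forms with nonnegative coefficients are Lorentzian, and so are products of Lorentzian polynomials.
- For positive $g_j$, the polynomial $\sum_j\binom mjg_jz^ju^{m-j}$ is Lorentzian if and only if $g_j$ is log-concave.
- A homogeneous linear operator on polynomials of degree at most $m_i$ in each $z_i$ preserves Lorentzian polynomials if its symbol, the image of $\prod_i(z_i+u_i)^{m_i}$, is Lorentzian.

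Take $2N$ labeled atoms and color each one by its copy. Let $\mathcal Z_j$ be the sum of all matrix elements of $e^{-\beta H}$ in the position basis, summed over colorings with $j$ atoms in the first copy. By Perron–Frobenius, $-\beta^{-1}\log\mathcal Z_j$ tends to the lowest bosonic energy in that sector. If $j_x$ atoms at $x$ have the first color, the potential energy is $V\sum_x(j_x-m_x/2)^2$ plus a function of the $m_x$.

Expand in the hopping, and fix the initial $m_x$ and the times and bonds of all hops. Up to a positive factor independent of $j$, the sum over labels and colors is the coefficient $c_j$ of $z^jz_*^{2N-j}$ in the polynomial built as follows.

1. Start with $\prod_x(z_*+z_x)^{m_x}$.
2. During a time $t$ without hops, multiply $z_x^{j_x}$ by $e^{-tV(j_x-m_x/2)^2}$.
3. At a hop $x\to y$, apply $1+(z_y-z_x)\partial_{z_x}/m_x$, which moves a uniformly chosen atom.
4. At the end, set every $z_x=z$.

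The symbol of step 2 is Lorentzian because the multiplier is log-concave. Step 3 sends $(z_x+u_x)^{m_x}$ to $(z_x+u_x)^{m_x-1}(z_y+u_x)$, so its symbol is a product of nonnegative linear forms. The same holds for step 4.

Hence $c_j$ is log-concave. Exchanging the colors gives $c_{N+1}=c_{N-1}$, so $c_N\ge c_{N+1}$. Summing over histories gives $\mathcal Z_N\ge\mathcal Z_{N+1}$. Let $\beta\to\infty$. ∎

Puig [7] excludes collapsed gaps with a Wronskian. Our substitute uses the path method for Dirichlet forms [18].

**Lemma 6.** *Let $\psi_0>0$ be the ground state of $H_\Lambda$ in a sector $N\le C|\Lambda|$. Let $\psi_1$ be a real eigenvector in that sector, higher in energy by $d$. Let $O$ be a number-conserving operator on an interval $Y$, with $\|O\|\le1$, that vanishes for $N_Y>C|Y|$. If*

$$|\langle\psi_1,O\psi_0\rangle-\langle\psi_0,O\psi_1\rangle|\ge\tfrac12,$$

*then $d\ge(J/|\Lambda|)^{C|Y|^2}$.*

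*Proof.* Put $f=\psi_1/\psi_0$ in the number basis. Summing over pairs of configurations that differ by one hop,

$$d=\sum|H_{nn'}|\,\psi_0(n)\psi_0(n')\,(f(n)-f(n'))^2 .$$

For such pairs the eigenvalue equation gives $J\psi_0(n')\le C|\Lambda|^2\psi_0(n)$.

Fix the configuration $o$ outside $Y$, with $N_Y\le C|Y|$. Let $\Psi_o$ be the maximum of $\psi_0$ given $o$, and let $d_o$ be the contribution to $d$ from hops inside $Y$ given $o$. There are at most $2^{C|Y|}$ inside configurations, and any two are joined by at most $C|Y|^2$ hops. So for any two of them,

$$|f(n)-f(n')|\le(|\Lambda|/J)^{C|Y|^2}\sqrt{d_o}/\Psi_o .$$

The difference in the hypothesis equals $\sum O_{nn'}\psi_0(n)\psi_0(n')(f(n)-f(n'))$. Its modulus is therefore at most $(|\Lambda|/J)^{C|Y|^2}\sum_o\Psi_o\sqrt{d_o}$. The last sum is at most $\sqrt d$. ∎

How are the resonances organized across length scales? Fix μ and put

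$$\sigma=\frac{\log(5/4)}{2\log C_0},\quad p=\frac8\sigma,\quad b=100p\tau,\qquad\eta_n=e^{-L_n^\sigma},\quad K_n=e^{L_n^{\sigma/2}}.$$

The first length $L_0$ is defined by $\eta_0=J$. For small $J$, every fixed power of $L_n$ is far below $K_n$, and every fixed power of $K_n$ is far below $\eta_n^{-\zeta/4}$.

Stage $n$ has a *window* $\mathcal W_n\subset\mathbb R/\mathbb Z$, consisting of the phases within $w_n$ of $\pm\omega_n$, and a lattice, either ℤ or ℤ+½. Its *centers* are the lattice points $x_0$ with phase $\varphi=\theta+x_0\alpha\in\mathcal W_n$. The *box* at $x_0$ consists of the sites within $\ell_n\in[L_n,2L_n]$ of $x_0$. Its Hamiltonian depends only on φ, and reflection maps φ to −φ. At stage 0 every site is a box and $\mathcal W_0$ is the whole circle. An interval is *$n$-admissible* if its ends are at least $3L_m$ from all stage-$m$ centers, for $1\le m\le n$.

We maintain five properties.

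**(I1)** For $\varphi\in\mathcal W_n$, let $e_n(\varphi)$ be the lowest box energy with $N_n+1$ atoms minus that with $N_n$ atoms. All other levels lie at least $1/K_n$ above the lower of these two.

**(I2)** The even function $e_n$ is monotone in $\cos2\pi\varphi$, with slope at least $\frac12-\sum_{m<n}\eta_m^{1/8}\ge\frac14$ in modulus. Let $s_n$ be the sign of $e_n'$ on $\mathcal W_n\cap(0,\frac12)$, and let $\vartheta_n$ minimize $|e_n|$ on $\mathcal W_n\cap[0,\frac12]$.

**(I3)** Either $e_n(\vartheta_n)=0$ or $\vartheta_n\in\{0,\frac12\}$. For $n\ge1$, $|\vartheta_n-\omega_n|\le w_n/2$.

**(I4)** For $n\ge1$, we have $w_n\ge L_n^{-12b}$, and centers are at least $L_n^3$ apart even if $w_n$ is doubled. The boxes are $(n-1)$-admissible.

**(I5)** For $n\ge1$, every $(n-1)$-admissible Λ has a frame in which all sites farther than $L_n/10$ from the stage-$n$ centers are $(L_n/100,\,w_n^3/2,\,\eta_n)$-rigid. Near a site, the frame depends only on the part of Λ within $L_n/10$. Such frames exist, with the same boxes, for every chemical potential μ′ with $|\mu'-\mu|\le w_n^3$.

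Properties (I1)–(I3) hold at stage 0 with $e_0=\bar nV+\epsilon-\mu$. By (3), $N_n\le CL_n$, so $|e_n'|\le K_n^{1/2}$. Property (I2) implies

$$|e_n(\varphi)|\ge2\|\varphi-\vartheta_n\|\,\|\varphi+\vartheta_n\|.\tag{7}$$

Let Λ be $n$-admissible, and let $Y$ be the dressed sites within $L_n/5$ of a center. By (I5), $H_Y$ is the same in Λ and in the box. By Lemma 4(ii), its low levels are those of the box up to $\mathcal O(\eta_n)$.

If the box has gap at least $3\delta'$, with $\eta_n^\zeta\le\delta'\le1/K_n$, then Lemma 4(i) makes $Y$ rigid. We say that the box is *resolved*. The sum of the $\nu_x$ over a resolved box is its ground-state particle number, and the $\nu_x$ are never changed in any other way.

At stage 0 these conclusions hold in the trivial frame. The hopping terms at a site are $\mathcal O(J)$ on low-energy states by Lemma 1. So the proof of Lemma 4 applies with the on-site Hamiltonians and no margins.

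For the inductive step write $K=K_n$, $\eta=\eta_n$, $L=L_{n+1}$, $w=w_{n+1}$ and $\omega=\omega_{n+1}$. If $|e_n(\vartheta_n)|>K^{-b}$, the procedure *stops*. Otherwise there are two cases.

*Nonresonant step.* Suppose $\|2\vartheta_n-k\alpha\|>K^{-b}$ for all $|k|\le K$. Put $L=K^{1/3}$, $\omega=\vartheta_n$, $w=K^{-4b}$, and keep the lattice. The old box at a new center is called *active*.

*Resonant step.* Suppose $\|2\vartheta_n-k\alpha\|\le K^{-b}$ for some $|k|\le K$. This $k$ is unique by the Diophantine condition. Let $\omega\in\{0,\frac12\}$ lie within $K^{-b}/2$ of $\vartheta_n-k\alpha/2$ modulo 1. Put $L=K^p$ and $w=K^{-b/4}$, and shift the lattice by $k/2$. The old boxes at $x_0\pm k/2$ are *active*. If $k\ne0$ there are two of them, and we speak of a *double step*.

In both cases the separation in (I4) follows from the Diophantine condition and the case assumption. To choose $\ell_{n+1}$, fix the central phase at ω and double the earlier windows. By (I4), stage $m$ excludes a fraction at most $C/L_m^2+CL_m/L$ of the lengths in $[L,2L]$. These fractions sum to less than one. Any remaining length works throughout the new window, because $w\le w_m$ and by reflection symmetry.

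To obtain (I5), resolve every old box whose phase is at least $w/2$ from $\pm\vartheta_n$. By (7) and (I1) its gap is at least $w^2/2$. By (3), the gap stays above $w^2/4$, with the same particle number, when μ changes by $w^3$. We may thus take $\delta'=w^3$. The unresolved boxes are all active.

Now iterate Lemma 3, starting from range $r=CL_n$ and accuracy $\eta^{1/2}$, for as long as the range stays below $L/100$. The number $j$ of iterations satisfies $C_0^j\ge L^{1/2}$. The final accuracy is therefore

$$\exp\big[-\tfrac12L_n^\sigma\,C_0^{2\sigma j}\big]\le\eta_{n+1}.$$

The losses in δ sum to less than $w^3/2$. The nonrigid zones and the radius of dependence grow by geometric sums, and stay below $L/10$. This proves (I5).

For (I1)–(I3), consider one new box. By (7), the Diophantine condition and the case assumption, its inactive old boxes have gap at least $w^{1/2}$. The active ones have $|e_n|\le Kw\ll w^{1/2}$. Resolve the inactive boxes in the stage-$n$ frame and apply Lemma 4(ii).

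The new box then has two low levels, or four in a double step. Their energy differences agree within $\eta^{1/2}$ with those of the uncoupled active boxes. All other levels are at least $w^{1/2}/4$ higher. By continuity and reflection, the particle numbers of the low levels are constant on the window.

The agreement extends to derivatives. By the Riesz projection formula, power sums of an isolated group of eigenvalues have three φ-derivatives bounded by fixed powers of $K$. Apply to the error $f$ the interpolation inequality $\|f'\|_\infty+\|f''\|_\infty\le C(\lambda^{-2}\|f\|_\infty+\lambda\|f'''\|_\infty)$, with $\lambda=\eta^{1/6}$. The first two derivatives then agree within $\eta^{1/7}$.

Suppose there is one active box, and let $e_{n+1}$ be the difference of the two low levels. Then (I1) holds, and the slope in $\cos2\pi\varphi$ changes by at most $\eta^{1/8}$. In a nonresonant step this is because $|\sin2\pi\varphi|\ge K^{-b}$ on the window. In a resonant step it is because $e_{n+1}-e_n$ is even about ω.

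In a nonresonant step the zero moves by at most $\eta^{1/3}$, which gives (I3). In a resonant step $|e_{n+1}(\omega)|\le K^{1-b}\ll w^2$. By (I2), either there is a zero within $w/2$ of ω, or $|e_{n+1}|$ is smallest at ω. This again gives (I3).

In a double step put $t=\varphi-\omega$ and $A(t)=e_n(\omega+t+k\alpha/2)$. The active boxes have addition energies $A(t)$ and $A(-t)$. Property (I2) gives $|A'|\ge cK^{-\tau}$, and second-order perturbation theory with (I1) gives $|A''|\le K^2$.

Denote the four low levels by $E_-,\ E_0<E_1,\ E_+$, with $N-1,N,N,N+1$ atoms. Put $R=(E_1-E_0)^2/4$ and $\bar E=(E_0+E_1)/2$. Within $\eta^{1/7}$ in $C^2$,

$$R\approx\tfrac14\big(A(t)-A(-t)\big)^2,\qquad\bar E-E_-\approx E_+-\bar E\approx\tfrac12\big(A(t)+A(-t)\big).$$

All these functions are even in $t$. For $t\ge0$, the derivatives of $\bar E-E_-$ and $E_+-\bar E$ are therefore at most $2K^2t$ in modulus, whereas

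$$(\sqrt R)'\ge cK^{-2\tau}t/(Kw)\ge K^3t .$$

Hence $e_-=E_0-E_-$ decreases with $|t|$ and $e_+=E_+-E_0$ increases with $|t|$. Both have slope at least 1 in modulus as functions of $\cos2\pi\varphi$. Their ranges are separated by

$$g=e_+(0)-e_-(0)=(E_++E_--2E_0)\big|_{t=0}.$$

We now show that $g>0$. At $t=0$ the box is reflection symmetric. Let $|ij\rangle$ be the dressed product state with $i$ and $j$ extra atoms in the left and right active boxes. By Lemma 4(ii), up to $\mathcal O(\eta)$, the eigenvectors $\psi_-$ and $\psi_+$ are $|00\rangle$ and $|11\rangle$, and $\psi_0,\psi_1$ are orthonormal combinations of $|10\rangle$ and $|01\rangle$.

The transition operator from the first combination to the second acts on an interval of length at most $2|k|$. For $n\ge1$ this uses $|k|\ge L_n^3$. After a cutoff in particle number, justified by Lemma 1, it satisfies the hypothesis of Lemma 6. Thus $d=E_1(0)-E_0(0)\ge(J/L)^{Ck^2}$.

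Next consider the imbalance $Z=\sum_x\operatorname{sgn}(x-x_0)n_x$. By symmetry its mean vanishes in $\psi_0$ and $\psi_\pm$. Since the gates conserve particle number, $Z-UZU^\dagger$ is supported near $x_0$, away from the active boxes. At stage 0 it is zero. Therefore

$$Z|ij\rangle=(j-i)|ij\rangle+\Phi|ij\rangle ,$$

where Φ acts only on dressed sites that are in the vacuum. The vanishing mean in $\psi_\pm$ forces $\langle\Omega,\Phi\Omega\rangle=\mathcal O(\eta)$. It follows that $\langle Z^2\rangle_{\psi_0}=1+\langle Z^2\rangle_{\psi_\pm}+\mathcal O(\eta)$.

Apply Lemma 5 with $W=\lambda(Z\otimes1+1\otimes Z)^2$, whose norm is at most $C\lambda L^2$. In the sector $(N,N)$ use perturbation theory with gap $d$. In the sector $(N+1,N-1)$ use the trial state $\psi_+\otimes\psi_-$. This gives

$$2E_0+2\lambda\langle Z^2\rangle_{\psi_0}-C\lambda^2L^4/d\le E_++E_-+\lambda\langle Z^2\rangle_{\psi_+}+\lambda\langle Z^2\rangle_{\psi_-}.$$

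With $\lambda=cdL^{-4}$ we obtain $g\ge\lambda$. Since $|k|\le K$, $\log(1/J)\le\log^2K$ and $K_{n+1}=e^{K^4}$,

$$\min(g,d)\ge(J/L)^{Ck^2}\ge e^{-K^3}\ge4/K_{n+1}.\tag{8}$$

If $e_+(0)\ge g/2$, take $e_{n+1}=e_-$. Otherwise $e_-(0)\le-g/2$, and we take $e_{n+1}=e_+$. Then (8) and the monotonicity of $e_\pm$ and $R$ give (I1) and (I2). Since $|e_\pm(0)|\le K^{1-b}$, (I3) follows as before. This completes the induction.

Which densities belong to these gaps? Let $\mathcal N_0(\Lambda)$ be the sum of $\bar n+\mathbf 1(e_0<0)$ over the sites of Λ. For $n$-admissible Λ, define

$$\mathcal N_n(\Lambda)=\mathcal N_{n-1}(\Lambda)+\sum_{\text{stage-}n\text{ boxes }B\subset\Lambda}\big[N_n+\mathbf 1(e_n<0)-\mathcal N_{n-1}(B)\big].$$

By construction, $\mathcal N_n(\Lambda)$ is the sum of the $\nu_x$ outside the stage-$n$ boxes, plus the ground-state particle numbers of these boxes. The brackets are piecewise constant functions of the phase, evaluated below. By equidistribution, $\mathcal N_n(\Lambda)/|\Lambda|$ has a limit $\rho_n$ independent of θ. We claim that

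$$\rho_n\equiv\kappa_n\alpha+2s_n\vartheta_n\pmod1,\tag{9}$$

where $\kappa_0=0$, $\kappa_{n+1}=\kappa_n+s_nk$ in a resonant step, and $\kappa_{n+1}=\kappa_n$ otherwise. In particular $|\kappa_n|\le L_n$.

Indeed $\rho_0=\bar n+2\vartheta_0$. With one active box, the bracket is $\mathbf 1(e_{n+1}<0)-\mathbf 1(e_n<0)$, whose integral is $2s_n(\vartheta_{n+1}-\vartheta_n)$. In a double step,

$$\mathcal N_n(B)=N-1+\mathbf 1(A(t)<0)+\mathbf 1(A(-t)<0).$$

So $\int(\mathcal N_n(B)-N)\,dt=2s_nt_0$, where $t_0$ is the zero of $A$ and $2t_0\equiv2\vartheta_n-k\alpha$. For $e_{n+1}=e_\pm$, the true particle number minus $N$ integrates to $\pm2|\vartheta_{n+1}-\omega|\equiv2s_{n+1}\vartheta_{n+1}$. This proves (9).

To compare $\rho_n$ with the true density, take $|\mu'-\mu|\le K_n^{-2}$. Resolve every stage-$n$ box whose gap at μ′ exceeds $3\eta_n^\zeta$. By (I1) and (I2), the phases of the other boxes have measure at most $C\eta_n^{\zeta/2}$.

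Now use $N=\sum_xUn_xU^\dagger$. Any long interval is an environment for its interior sites. A rigid site contributes $\nu_x+\mathcal O(\eta_n)$ by (4), and any other site contributes at most $CL_n$ by (3). Every limit point $\rho(\mu')$ of $\langle N\rangle/|\Lambda|$ therefore satisfies

$$\Big|\rho(\mu')-\rho_n-\int_{\mathcal W_n}\big[\mathbf 1(e_n<\mu'-\mu)-\mathbf 1(e_n<0)\big]d\varphi\Big|\le\eta_n^{\zeta/3}.\tag{10}$$

There is also an exact statement. Suppose that *all* stage-$n$ boxes have gap at least $K_n^{-2b}$, at some μ′ allowed by (I5). Resolve them all and iterate Lemma 3 indefinitely. The accuracy tends to zero, the $\nu_x$ stay fixed, and δ stays bounded below. Hence $\rho(\mu')$ is exactly the mean of the $\nu_x$.

In this situation $\|Q_\Lambda T\|<1$ once the accuracy is below $1/|\Lambda|$. Since $P_\Lambda$ has rank one, the low-energy space is one-dimensional. So every $n$-admissible Λ has a unique ground state and a uniform gap.

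This exact statement applies in two situations.

- If the procedure stops at stage $n$, then $\vartheta_n\in\{0,\frac12\}$. The chain is gapped near μ, with $\rho=\rho_n\equiv\kappa_n\alpha$.
- After a double step, let $\mu'-\mu$ lie in the middle half of $(e_-(0),e_+(0))$. Then $|\mu'-\mu|\le K^{1-b}\le w^3$. By (8), every new box has $N$ atoms and gap at least $1/K_{n+1}$. Thus $\rho(\mu')=\rho_n-2s_nt_0\equiv\kappa_{n+1}\alpha$.

In particular, *every double step produces a plateau of width at least $g/2$ with label $\kappa_{n+1}$*.

We can now prove the theorem. If the procedure stops, the density exists and is constant near μ. If it never stops, (10) gives $\rho(\mu)=\lim\rho_n$. It also gives continuity, because the integral is at most $C/K_n$ by (I2). Monotonicity holds in every finite volume. This proves (a).

For (b), let $\rho(\mu)=m+\kappa\alpha$ with $\kappa\ne0$. If the procedure stops at stage $n$, then $\kappa_n=\kappa$. Otherwise choose $n$ with $K_n\ge|\kappa|+L_n$. By (9) and (10),

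$$\|2\vartheta_n-s_n(\kappa-\kappa_n)\alpha\|\le\eta_n^{\zeta/3}.$$

The next step is then resonant, with $\kappa_{n+1}=\kappa$.

Since $\kappa_0=0$, in either case some double step $n\to n+1$ produces the label κ. The density of its plateau is congruent to $\rho(\mu)$ modulo 1 and differs from it by less than 1. The two are therefore equal.

For $n=0$, the index $k$ of this step has $|k|=|\kappa|$, and $L\le1/J$. For $n\ge1$ we have $|k|\ge L_n^3$, so $|k|/2\le|\kappa|\le2|k|$ and $\log L\le C|k|$. In both cases (8) gives a width of at least $J^{C|\kappa|^3}$.

At the same stage, $e_n$ has a simple zero inside its window and $|e_n'|\le K_n^{1/2}$. So (10) gives $\rho(\mu\pm\eta_n^{\zeta/4})\ne\rho(\mu)$. The upper bound on the width follows from $\eta_n=e^{-\log^2K_n}\le J$ and $|\kappa|\le2K_n$.

For (c), suppose that the procedure never stops. At every stage $|e_n(\vartheta_n)|\le K_n^{-b}$, while $e_n$ varies by at least $cw_n^2\gg K_n^{-2}$ on its window. For one choice of sign in $\mu'=\mu\pm K_n^{-2}$, the integral in (10) then exceeds $K_n^{-3}$ in modulus. So ρ is not constant near μ. Local constancy therefore forces the procedure to stop, which gives the label and the gap.

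Conversely, Lemma 5 with $W=0$ shows that the lowest energy is convex in $N$. A gap of at least $g_0$ along a sequence of intervals then fixes the particle number for $|\mu'-\mu|<g_0$. Hence ρ is constant near μ.

For (d), Σ is closed by definition. It contains no interval, by (b) and the density of $\mathbb Z+\alpha\mathbb Z$. It has no isolated point in the interior of $\mathcal I$, because ρ is continuous.

By (10) at stage 0, ρ converges uniformly to the atomic density as $J\to0$. Integer plateaus therefore occupy a vanishing part of $\mathcal A\cap\mathcal I$. By (b), the widths of all other plateaus sum to at most $CJ^c$. At distance greater than $K_0^{-b}$ from $\mathcal A$, the procedure stops at once. This proves (d). ∎

In summary, the few stable configurations of a small superlattice cell become a full devil's staircase in the infinite incommensurate chain. At one fixed tunneling and finite repulsion, every allowed density in the range treated has its own gapped plateau. The threshold $J_0$ is very small and has not been estimated, and the bounds on the widths are not expected to be sharp. The proof does not cover Liouville frequencies or overlapping bands. The latter include unit filling at $V<\Delta$, where Ref. [2] places its Bose glass.
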